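\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ball}{\mathbb B}
\newcommand{\OT}{{\rm OT}}
\newcommand{\ROT}{{\rm ROT}}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
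\title{Sharp Asymptotics for Empirical Optimal Transport\\ with and without Regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exact first correction to the optimal transport cost when one or both marginals are replaced by empirical measures and an entropic or $L^p$ penalty of any vanishing strength, possibly zero, is added. The result holds in dimension $d\ge3$, for the quadratic cost and for twisted $C^2$ costs, and requires no regularity of the optimal map. After subtracting the sample averages of the Kantorovich potentials and rescaling, the cost converges in $L^1$ to the integral of a universal function, defined by a stationary transport problem between Poisson processes. This function connects the constant of random matching with the Gaussian and Barenblatt constants of the population problem. Without regularization, we obtain the constant in the $n^{-2/d}$ bias of the plug-in estimator, a non-centered Gaussian limit in the critical dimension four, and an estimator from which this bias is removed.
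\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\mu,\nu$ be probability measures on $\R^d$, let $\Pi(\mu,\nu)$ be the set of their couplings, and let $c$ be a cost function. We consider the optimal transport (OT) problem and its regularized versions,
\begin{align*}
\OT(\mu,\nu)&:=\inf_{\pi\in\Pi(\mu,\nu)}\int c\,d\pi,\\
\ROT_{\eps,p}(\mu,\nu)&:=\inf_{\pi\in\Pi(\mu,\nu)}\left\{\int c\,d\pi+\eps\int\Upsilon_p\Big(\frac{d\pi}{d(\mu\otimes\nu)}\Big)d(\mu\otimes\nu)\right\}.
\end{align*}
Here $\Upsilon_1(s)=s\log s$ gives entropic optimal transport (EOT), and $\Upsilon_p(s)=s^p$ for $p>1$ gives $L^p$-regularization. The penalty is infinite unless $\pi\ll\mu\otimes\nu$, and $\ROT_{0,p}:=\OT$.

In applications the marginals are usually known through samples. The number that is computed is then $\ROT_{\eps,p}(\mu_m,\nu_n)$, where $\mu_m$ and $\nu_n$ are the empirical measures of independent i.i.d.\ samples of sizes $m$ and $n$. We set $\mu_\infty:=\mu$ and $\nu_\infty:=\nu$ to include one-sample problems. This number differs from $\OT(\mu,\nu)$ because of the penalty and because of sampling. For the quadratic cost and a uniformly elliptic Brenier potential, Cardoso-Perell\'o, Gonz\'alez-Sanz and Nutz \cite{CGN} found the exact size of the first error. It comes from spreading the optimal coupling over the length $\eps^{1/D}$, where
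\[
D:=d(p-1)+2.
\]
The second error is the curse of dimensionality, and comes from the spacings $m^{-1/d}$ and $n^{-1/d}$ of the samples. When these lengths are comparable, the two errors interact.

\paragraph{Contributions.}
We find the exact asymptotics of $\ROT_{\eps,p}(\mu_m,\nu_n)$ in dimension $d\ge3$, for all relative sizes of the three lengths. Let $r\to0$ be the largest of them and let $(a,b)$ be Kantorovich potentials of $\OT(\mu,\nu)$. Theorem~\ref{th:main} states that
\begin{equation}\label{eq:intro1}
\ROT_{\eps,p}(\mu_m,\nu_n)=\int a\,d\mu_m+\int b\,d\nu_n+\one_{\{p=1\}}\,d\,\eps\log\frac1r+r^2\int F(\sigma(x))\,d\mu(x)+o_{L^1}(r^2).
\end{equation}
The function $F$ depends only on $d$, $p$ and the limiting ratios of the three lengths. The cost and the marginals enter through the explicit function $\sigma$ in \eqref{eq:sigma}. Nothing is assumed about the regularity of the optimal map $T$. For $d\ge5$, the quadratic cost and $p>1$, we need only a density for $\mu$ and a moment condition. For $d=3,4$ we ask that $\mu$ have a continuous positive density on a Lipschitz domain, while $\nu$ can be any compactly supported measure. For EOT, the marginals must also have finite entropy.

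The unregularized case is of independent interest. For $c=\|x-y\|^2$, densities $f_\mu,f_\nu$ and $m=n$, it gives
\begin{equation}\label{eq:intro2}
\lim_{n\to\infty}n^{2/d}\big(\E\,\OT(\mu_n,\nu_n)-\OT(\mu,\nu)\big)=\beta_d\int[f_\mu(x)f_\nu(T(x))]^{-1/d}\,d\mu(x),
\end{equation}
where $\beta_d$ is the constant of quadratic random matching on the unit cube. The integral is the formal limit as $p\to\infty$ of the one found in \cite{CGN}. In dimension four, bias and fluctuations have the same order, and \eqref{eq:intro1} shows that $\sqrt n\,(\OT(\mu_n,\nu_n)-\OT(\mu,\nu))$ has a Gaussian limit whose mean is \eqref{eq:intro2}. Comparing two sample sizes removes this mean, with no need to know $\beta_d$ or the densities (Corollary~\ref{co:stat}).

At the other extreme, $F$ reduces to the Gaussian and Barenblatt constants of \cite{CGN}. These remain valid for empirical marginals if $(m\wedge n)\eps^{d/D}\to\infty$, and they are strictly too small if this product has a finite positive limit (Lemma~\ref{le:F}). In the latter regime $F$ is given by a convex variational problem. We have no closed form for it, and we know of none even for $\beta_d$. Dimensions one and two have different scalings and are not treated.

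\paragraph{Relation to previous results.}
For population marginals, sharp expansions were obtained for EOT in \cite{Pal}, for $p=2$ in \cite{GGM}, and for all $p$ in \cite{CGN}. For EOT with non-degenerate costs, see \cite{CPT} for the order of the correction and \cite{NPPT} for a first-order $\Gamma$-expansion. The case $m=n=\infty$ is included in our statement only for comparison. For empirical marginals, \cite{GNS} gives finite-sample bounds with explicit dependence on $\eps$, and \cite{Mordant} derives limit distributions for entropic self-transport with decreasing regularization. We are not aware of exact asymptotics when the regularization length is comparable to the spacing of the sample.

Without regularization, the order $n^{-2/d}$ of the bias was established in \cite{CRLVP,MNW} for $d\ge5$, and in \cite{MBNW} also for $d=3,4$ when the Brenier potential is uniformly elliptic and the densities are regular. The central limit theorems of \cite{dBL,dBGL} hold in all dimensions but are centered at the expectation. Centering at $\OT(\mu,\nu)$ is possible for $d\le3$ by empirical process theory \cite{HKMS}. The survey \cite{survey} discusses this centering problem.

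Exact constants have mostly been studied for $\mu=\nu$, which is the random matching problem. The limit exists for the uniform law on a cube \cite{BB,DSS,GT}. For other densities, \cite{BB,DSS} gave upper and lower bounds with two constants that were conjectured to agree. Their equality was proved in \cite{HGT} for the quadratic one-sample problem, in \cite{Xu} for quadratic bipartite matching, and in \cite{HW} for general exponents, by comparison with the stationary transport cost of \cite{HS}. Lemma~\ref{le:partial} and Proposition~\ref{pr:cube} together are a regularized version of that equality, which we prove directly. For $\mu\ne\nu$, the closest work is \cite{Xu}, which concerns random matching between distinct distributions in dimension two and has an appendix on higher dimensions. We claim no priority for \eqref{eq:intro2} in the case of smooth data. Our contribution is the joint limit \eqref{eq:intro1} for general costs and arbitrarily rough optimal maps.

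The upper bound follows the strategy of \cite{CGN}, in which a leading subcoupling carries the constant and the remaining mass is completed separately. The completion has to be different here, because the two remaining marginals are random and do not coincide. Other borrowed ideas are credited where they are used.

\paragraph{Organization of the paper.}
Section~\ref{se:main} contains the results, their comparison with the population limits, and an outline of the argument. The lower bound is proved in Section~\ref{se:lower} and the upper bound in Section~\ref{se:upper}. Section~\ref{se:omitted} contains the proofs postponed along the way.

\section{Main results}\label{se:main}

\subsection{General notation}
We write $\cL^d$ for Lebesgue measure, $|U|$ for the volume of a set, $|\pi|$ for the mass of a positive measure, and $Q:=(0,1)^d$. An absolutely continuous measure is identified with its density when convenient. For symmetric matrices, $\preceq$ and $\prec$ denote the usual orders, and $\|z\|_A^2:=z\cdot Az$. The supports of $\mu,\nu$ are $\cX,\cY$. The letter $C$ denotes constants that may change from line to line and never depend on $r$. We often use Young's inequality
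\begin{equation}\label{eq:young}
s(u+t\log s)\ge-te^{-u/t},\qquad s\ge0,\ t>0,\ u\in\R.
\end{equation}

\subsection{Assumptions}
The following are in force throughout.
\begin{enumerate}[label={\rm(A\arabic*)},leftmargin=*]
\item\label{A1} We have $d\ge3$, and $\mu$ has a density $f=f_\mu$.
\item\label{A2} One of the following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item $c(x,y)=\|x-y\|^2$, and $\mu,\nu$ have finite second moments.
\item $\cX,\cY$ are compact, $c$ is $C^2$ near $\cX\times\cY$, and $c$ is twisted: $\nabla_xc(x,\cdot)$ is injective on $\cY$ for each $x\in\cX$, and $\nabla_yc(\cdot,y)$ is injective on $\cX$ for each $y\in\cY$.
\end{enumerate}
\item\label{A3} If $p=1$, then $\nu$ has a density $f_\nu$, both $\int\log f_\mu\,d\mu$ and $\int\log f_\nu\,d\nu$ are finite, and $\nabla^2_{xy}c$ is invertible on $\cX\times\cY$.
\end{enumerate}
Case (b) includes $\|x-y\|^s$ for $s\ge2$, and for $s>1$ if the supports are disjoint. When $\eps=0$ the value of $p$ is irrelevant, so \ref{A3} is not needed. The upper bound uses one of two further hypotheses.
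\begin{enumerate}[label={\rm(H\arabic*)},leftmargin=*]
\item\label{H1} We have $d\ge5$, and $\mu,\nu$ have finite moments of some order $q>2d/(d-2)$.
\item\label{H2} The set $\cX$ is the closure of a bounded connected open set $\Omega$ with Lipschitz boundary, $f$ is continuous and positive on $\cX$, and $\cY$ is compact.
\end{enumerate}
Some connectedness is necessary for $d\le4$. If $\mu=\nu$ is uniform on two separated balls, a mass of order $n^{-1/2}$ must cross the gap.

We fix the potentials as follows (see \cite[Chapters~5 and~10]{Villani}). In case (a), let $\varphi$ be a Brenier potential, $T=\nabla\varphi$, $a=\|\cdot\|^2-2\varphi$ and $b=\|\cdot\|^2-2\varphi^*$. In case (b), which we use whenever it applies, modify $c$ away from $\cX\times\cY$ so that $c\in C^2_c(\R^{2d})$, and take optimal potentials with
\[
a(x)=\min_{y\in\cY}\{c(x,y)-b(y)\},\qquad b(y)=\min_{x\in\cX}\{c(x,y)-a(x)\},\qquad x,y\in\R^d.
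\]
If $a$ is differentiable at $x\in\cX$, the first minimum is attained at a unique point $T(x)$, and $T$ is the optimal map. In both cases $a$ is semiconcave, so it has a Hessian $\mu$-a.e.\ in the sense of Alexandrov. Set
\begin{equation}\label{eq:sigma}
A(x):=\tfrac12\big[\nabla^2_{xx}c(x,T(x))-\nabla^2a(x)\big]\succeq0,\qquad \sigma(x):=f(x)^{-2/d}(\det A(x))^{1/d}.
\end{equation}
If $\nu$ has a density and $\nabla^2_{xy}c$ is invertible on $\cX\times\cY$, then Lemma~\ref{le:gap} gives
\begin{equation}\label{eq:jac}
\sigma(x)=\frac12\left(\frac{|\det\nabla^2_{xy}c(x,T(x))|}{f_\mu(x)f_\nu(T(x))}\right)^{1/d}\qquad\mu\text{-a.e.}
\end{equation}

\subsection{Results}
We consider a sequence of parameters $m,n\in\mathbb N\cup\{\infty\}$, $\eps\ge0$ and $r>0$, whose index is suppressed, such that
\begin{equation}\label{eq:regime}
r\to0,\qquad mr^d\to\lambda\in(0,\infty],\qquad nr^d\to\lambda'\in(0,\infty],\qquad \eps r^{-D}\to t\in[0,\infty),
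\end{equation}
and $(t,\lambda,\lambda')\ne(0,\infty,\infty)$. This covers all regimes: if $m,n\to\infty$, $\eps\to0$ and $r:=\max\{m^{-1/d},n^{-1/d},\eps^{1/D}\}>0$, then every subsequence has a further subsequence satisfying \eqref{eq:regime}. Put
\[
\ell(s):=t\log s\ \text{ if }p=1,\qquad \ell(s):=ts^{p-1}\ \text{ if }p>1,\qquad \Phi(s):=s\,\ell(s),\quad\Phi(0):=0.
\]
Then $\ell$ is nondecreasing and $\Phi$ is convex. We call $p=1$, $t>0$ the \emph{entropic case}. In all other cases $\ell\ge0$.

We now define $F$. For $\lambda<\infty$, let $\xi_\lambda$ be a Poisson process of intensity $\lambda$ on $\R^d$ in which each point carries mass $1/\lambda$, and let $\xi_\infty:=\cL^d$. Let $\xi,\xi'$ be independent with the laws of $\xi_\lambda,\xi_{\lambda'}$. A measurable function $h(x,y)=h(x,y;\xi,\xi')$ is \emph{invariant} if it is unchanged when its four arguments are translated by the same vector. For invariant $h\ge0$, the Mecke formula \cite[Theorem~4.1]{LP} and stationarity give
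\begin{equation}\label{eq:mecke}
\langle h\rangle:=\E\int_{Q\times\R^d}h\,d(\xi\otimes\xi')=\int_{\R^d}\E\,h\Big(0,z;\xi+\frac{\delta_0}{\lambda},\xi'+\frac{\delta_z}{\lambda'}\Big)dz=\E\int_{\R^d\times Q}h\,d(\xi\otimes\xi').
\end{equation}
Thus $\langle\cdot\rangle$ is integration against a $\sigma$-finite measure $\mathbb M$ under which $z:=y-x$ is distributed according to $\cL^d$. A \emph{stationary subplan} is an invariant $P\ge0$ such that, almost surely, the marginals of $P\,\xi\otimes\xi'$ are at most $\xi$ and $\xi'$. It is a \emph{stationary plan} if they equal $\xi$ and $\xi'$, or equivalently if $\langle P\rangle=1$. For a number $\sigma>0$, define
\begin{equation}\label{eq:F}
\cC_\sigma(P):=\big\langle\sigma\|z\|^2P+\Phi(P)\big\rangle,\qquad F(\sigma)=F_{t,\lambda,\lambda'}(\sigma):=\inf\{\cC_\sigma(P):P\text{ stationary plan}\}.
\end{equation}
The negative part of the integrand is integrable by \eqref{eq:young}. Outside the entropic case we set $F(0):=0$. In the entropic case, $\sigma(x)>0$ for $\mu$-a.e.\ $x$ by \eqref{eq:jac}.

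\begin{theorem}\label{th:main}
Assume \ref{A1}--\ref{A3} and either \ref{H1} or \ref{H2}. Then $F\circ\sigma\in L^1(\mu)$ and, along \eqref{eq:regime},
\begin{equation}\label{eq:main}
\frac{\ROT_{\eps,p}(\mu_m,\nu_n)-\int a\,d\mu_m-\int b\,d\nu_n-\one_{\{p=1\}}\,d\,\eps\log(1/r)}{r^2}\longrightarrow\int F(\sigma(x))\,d\mu(x)
\end{equation}
in $L^1(\PP)$.
\end{theorem}

For $t=0$ we have $F(\sigma)=\beta_d(\lambda,\lambda')\sigma$, where $\beta_d(\lambda,\lambda'):=F_{0,\lambda,\lambda'}(1)$. This constant is positive: if $\lambda<\infty$, say, the mass of $\xi'$ must travel at least to the nearest atom of $\xi$. Applying the theorem to the uniform law on $Q$ identifies $\beta_d(1,1)$ with the constant $\beta_d$ in \eqref{eq:intro2}.

\begin{corollary}[Bias and limit laws]\label{co:stat}
Assume \ref{A1}, \ref{A2} and either \ref{H1} or \ref{H2}. Let $N:=m\wedge n$ be finite and tend to infinity, with $m/N\to\lambda$ and $n/N\to\lambda'$. Set $\mathfrak b:=\beta_d(\lambda,\lambda')\int\sigma\,d\mu$.
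\begin{enumerate}[label={\rm(\roman*)}]
\item We have $N^{2/d}\big(\E\,\OT(\mu_m,\nu_n)-\OT(\mu,\nu)\big)\to\mathfrak b$.
\item If $d=4$, then $\sqrt N\big(\OT(\mu_m,\nu_n)-\OT(\mu,\nu)\big)$ converges in law to the normal distribution with mean $\mathfrak b$ and variance ${\rm Var}_\mu(a)/\lambda+{\rm Var}_\nu(b)/\lambda'$.
\item If $d\ge5$, then $N^{2/d}\big(\OT(\mu_m,\nu_n)-\OT(\mu,\nu)\big)\to\mathfrak b$ in $L^1$.
\item Suppose the finite sample sizes are even. Let $\OT^{(1)}$ and $\OT^{(2)}$ be the costs computed from the first and second halves of the samples, and let
\[
\widehat\OT:=\frac{2^{2/d}\,\OT(\mu_m,\nu_n)-\frac12(\OT^{(1)}+\OT^{(2)})}{2^{2/d}-1}.
\]
Then {\rm(i)--(iii)} hold with $\widehat\OT$ in place of $\OT(\mu_m,\nu_n)$ and $0$ in place of $\mathfrak b$.
\end{enumerate}
\end{corollary}

\subsection{Relation between the empirical and population limits}
The function $F$ is nondecreasing and concave in $\sigma$, and symmetric in $(\lambda,\lambda')$. The next lemma, proved in Section~\ref{se:omitted}, describes its dependence on the intensities. In it we allow $(t,\lambda,\lambda')=(0,\infty,\infty)$, where \eqref{eq:F} gives $F=0$.

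\begin{lemma}\label{le:F}
Let $\sigma>0$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For $t>0$,
\[
F_{t,\infty,\infty}(\sigma)=-\frac d2\,t\log\frac{\pi t}{\sigma}\quad\text{if }p=1,\qquad F_{t,\infty,\infty}(\sigma)=\mathfrak C_{d,p}\,t^{2/D}\sigma^{1-2/D}\quad\text{if }p>1,
\]
where $\mathfrak C_{d,p}$, the minimum of $\int(\|z\|^2\kappa+\kappa^p)\,dz$ over probability densities $\kappa$, is the constant of \cite{CGN}.
\item For $\theta>0$,
\[
F_{t,\infty,\lambda'}(\sigma)\le F_{t,\lambda,\lambda'}(\sigma)\le F_{t,\infty,\lambda'}((1+\theta)\sigma)+C_d(1+\theta^{-1})\,\sigma\lambda^{-2/d}.
\]
\item If $t>0$ and $\lambda\wedge\lambda'<\infty$, then $F_{t,\lambda,\lambda'}(\sigma)>F_{t,\infty,\infty}(\sigma)$.
\end{enumerate}
\end{lemma}

For the quadratic cost, inserting (i) and \eqref{eq:jac} into \eqref{eq:main} with $r=\eps^{1/D}$ gives exactly the two expansions of \cite{CGN}. By (ii), they are also the limits of our formula as $\lambda,\lambda'\to\infty$. By (iii), they fail at every finite intensity, unless $\sigma=0$ $\mu$-a.e.

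Applying (ii) in both intensities yields
\begin{equation}\label{eq:Fbounds}
F_{t,\infty,\infty}(\sigma)\le F(\sigma)\le F_{t,\infty,\infty}(4\sigma)+C\sigma\le C(1+\sigma).
\end{equation}
Hence $F$ is finite and continuous on $(0,\infty)$, and outside the entropic case it is nonnegative and continuous at $0$. In the entropic case, $\log\sigma\in L^1(\mu)$ by \eqref{eq:jac} and \ref{A3}. Consequently
\[
I:=\int F(\sigma(x))\,d\mu(x)\in(-\infty,\infty]
\]
is well defined, and it is finite if $\sigma\in L^1(\mu)$.

\subsection{Proof idea}
Write the second sample as the image under $T$ of a sample from $\mu$. After subtracting the potentials, the cost of sending $x$ to $T(x')$ is approximately $\|x-x'\|^2_{A(x')}$. Near a typical point and at scale $r$, a linear change of variables turns the samples into $\xi,\xi'$ and this cost into $r^2\sigma(x')\|z\|^2$. This suggests \eqref{eq:main}.

For the lower bound, we restrict a coupling to compact sets on which $f$ and $A$ are almost constant. Averaging over translations produces a stationary subplan of almost full mass, and by compactness its cost cannot be much smaller than $F$.

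The upper bound has two main steps. First, a stationary plan must be turned into a coupling of two finite samples on a cube. We multiply it by a smooth cutoff. The resulting error in the marginals is of order $r$, and correcting such an error could cost as much as the main term. However, the plan can be chosen with zero mean displacement, and then the ergodic theorem makes the error $o(r)$ in a negative Sobolev norm.

Second, the local couplings must be completed to a global one. Without regularity, the Hessian of the potential is only a measure, so a short displacement need not be cheap. For $d\ge5$, exchanging the two samples reduces the remainder to a Euclidean matching in Minty's coordinates. For $d=3,4$, even the imbalance between two large regions is too costly to be moved directly. We leave a fraction $\delta$ of each atom unused and let the imbalance flow through this reserve. We then bound the mean of the resulting coupling \emph{pointwise}, so that it can be integrated against the Hessian measure. The singular part of that measure does not contribute to the leading term, because the determinants of its local averages are bounded in $L^1$.

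\section{Lower bound}\label{se:lower}

\subsection{Auxiliary lemmas}

\subsubsection{The duality gap}
Let $(X_i)$ and $(X_j')$ be independent i.i.d.\ sequences with law $\mu$ and empirical measures $\mu_m,\mu_n'$, and let $\mu'_\infty:=\mu$. We may assume that $\nu_n=T_\#\mu_n'$. Define
\[
\Delta(x,x'):=c(x,T(x'))-a(x)-b(T(x'))\ge0
\]
and, for positive measures $\pi\ll\mu_m\otimes\mu_n'$,
\begin{equation}\label{eq:E}
P_\pi:=r^d\frac{d\pi}{d(\mu_m\otimes\mu_n')},\qquad \cJ(\pi):=\int\Big(\frac{\Delta}{r^2}+\ell(P_\pi)\Big)d\pi,\qquad \cE:=\inf_{\pi\in\Pi(\mu_m,\mu_n')}\cJ(\pi).
\end{equation}
If $t=\eps r^{-D}$, the quotient in \eqref{eq:main} equals $\cE$. Indeed, pushing $\pi$ forward by ${\rm Id}\times T$ does not increase the penalty. Conversely, a coupling of $\mu_m,\nu_n$ with density $h(x,y)$ lifts to a coupling of $\mu_m,\mu_n'$ with density $h(x,T(x'))$ and the same penalty. Until the last step of Section~\ref{se:conclusion} we study $\cE$ with $t$ fixed.

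The penalty is jointly convex in the coupling and the reference measure. By averaging couplings, $\cE$ therefore satisfies Jensen's inequality in each marginal. Since $\E[\mu_k\mid\mu_m]=\mu_m$ for $k\le m\le\infty$,
\begin{equation}\label{eq:mono}
\E\,\cE\text{ is nonincreasing in $m$ and in $n$, for fixed $r$ and $t$.}
\end{equation}

For convex $\varphi$, write $\Delta_\varphi(x,x'):=2[\varphi(x)-\varphi(x')-\nabla\varphi(x')\cdot(x-x')]$. The following facts are proved in Section~\ref{se:omitted}.

\begin{lemma}\label{le:gap}
\begin{enumerate}[label={\rm(\roman*)}]
\item In case {\rm(a)}, $\Delta=\Delta_\varphi$. In case {\rm(b)}, there are a convex $\varphi:\R^d\to\R$ and a bounded matrix field $S\preceq0$ such that $\Delta\le\Delta_\varphi$, $A=\nabla^2\varphi+S$, and
\[
\Delta(x'+z,x')=\Delta_\varphi(x'+z,x')+z\cdot S(x')z+o(\|z\|^2)\quad\text{uniformly in }x'.
\]
\item For $\mu$-a.e.\ $x'$, we have $\Delta(x'+z,x')=\|z\|^2_{A(x')}+o(\|z\|^2)$.
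\item For $\mu$-a.e.\ $x'$ and every matrix $A'$ with $0\prec A'\prec A(x')$, there is $\rho>0$ such that $\Delta(x,x')\ge\min\{\|x-x'\|_{A'}^2,\rho\}$ for all $x\in\cX$.
\item If $\nu\ll\cL^d$ and $\nabla^2_{xy}c$ is invertible on $\cX\times\cY$, then \eqref{eq:jac} holds.
\end{enumerate}
\end{lemma}

The entropic penalty can be negative. The next lemma shows that a part of the coupling with small mass cannot gain much from this. Its first step is the use of Minty's trick from \cite{CPT}.

\begin{lemma}\label{le:discard}
For every $\eta>0$ there are a constant $M\ge0$, independent of $r$, and random variables $Z\ge0$ with $\E Z\le\eta$ such that
\[
\int\Big(\frac{\Delta}{2r^2}+\ell(P_\pi)\Big)d\pi'\ge-M|\pi'|-Z
\]
for all couplings $\pi$ in \eqref{eq:E} and all $0\le\pi'\le\pi$. Outside the entropic case one can take $M=Z=0$.
\end{lemma}

\begin{proof}
Only the entropic case requires proof. Let $G(x,y):=c(x,y)-a(x)-b(y)$. We first show that
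\begin{equation}\label{eq:minty}
\int_{\cX\times\cY}e^{-G(x,y)/s-\|x\|^2-\|y\|^2}\,dx\,dy\le Cs^{d/2},\qquad s>0.
\end{equation}
Cover $\cX\times\cY$ by finitely many products of convex sets, on each of which there is an invertible matrix $B$ with $z\cdot\nabla^2_{xy}c\,Bz\ge\|z\|^2/2$ for all $z$. In case (a), take $\R^d\times\R^d$ and $B=-{\rm Id}$. Let $(x,y),(x',y')\in\cX\times\cY$ lie in one such product and in the same plane $\{y-Bx=u\}$. Since $G(x,y'),G(x',y)\ge0$,
\[
G(x,y)+G(x',y')\ge c(x,y)+c(x',y')-c(x,y')-c(x',y)\ge\tfrac12\|x-x'\|^2.
\]
Choose $(x',y')$ to minimize $G$ on this section up to an error $s$. Then $2G(x,y)+s\ge\|x-x'\|^2/2$, so the integral of $e^{-G/s}$ over the section is at most $Cs^{d/2}$. Integrating in $u$, with $\|x\|^2+\|y\|^2\ge\|u\|^2/C$, gives \eqref{eq:minty}.

Let $\psi(x):=\log(1+f(x))+\|x\|^2$ and $\psi'(x'):=\log(1+f_\nu(T(x')))+\|T(x')\|^2$. Both are in $L^1(\mu)$. Apply \eqref{eq:young} with $s=P_\pi$ and $u=\Delta/(2r^2)+t(M_0+\psi(x)+\psi'(x'))$, and integrate against $r^{-d}\frac{d\pi'}{d\pi}\,\mu_m\otimes\mu_n'$. This gives the assertion with $M=3tM_0$ and
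\[
\frac Zt=\int(\psi-M_0)_+d\mu_m+\int(\psi'-M_0)_+d\mu_n'+\frac{e^{-M_0}}{r^d}\int e^{-\Delta/(2tr^2)-\psi(x)-\psi'(x')}d(\mu_m\otimes\mu_n').
\]
By \eqref{eq:minty}, the last term has mean at most $Ce^{-M_0}$. Hence $\E Z\le\eta$ for large $M_0$.
\end{proof}

\subsubsection{Partial transport between Poisson processes}
Obtaining stationary couplings by averaging over translations and taking weak limits goes back to \cite{HS}. We need a version for subplans.

\begin{lemma}\label{le:lagrange}
The infimum in \eqref{eq:F} is attained. Moreover, for every compact $\Sigma\subset(0,\infty)$ and $\eta>0$ there is $K>0$ such that, for all $\sigma\in\Sigma$ and all stationary subplans $P$,
\begin{equation}\label{eq:lagrange}
\cC_\sigma(P)+K(1-\langle P\rangle)\ge F(\sigma)-\eta.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:young}, uniformly in $\sigma\in\Sigma$,
\begin{equation}\label{eq:coercive}
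\cC_\sigma(P)\ge\tfrac\sigma2\langle\|z\|^2P\rangle+\langle\Phi(P)_+\rangle-C.
\end{equation}
Let $P_k$ be subplans with $\langle P_k\rangle\to1$, let $\sigma_k\to\sigma$ in $\Sigma$, and suppose that $\cC_{\sigma_k}(P_k)\to v\in\R$. We claim that some stationary plan satisfies $\cC_\sigma(P)\le v$.

By \eqref{eq:coercive}, $\langle\|z\|^2P_k\rangle$ is bounded, so $\cC_\sigma(P_k)\to v$ as well. If $\lambda\wedge\lambda'<\infty$, the marginal constraints give $P_k\le\lambda\wedge\lambda'$. Otherwise $t>0$, so $\Phi$ is superlinear, and $\langle\Phi(P_k)_+\rangle$ is bounded. In both cases $(P_k)$ is relatively weakly compact in $L^1(\mathbb M)$ by the Dunford--Pettis theorem. By Mazur's lemma, suitable convex combinations of the tails of the sequence converge in $L^1(\mathbb M)$ and a.e.\ to some $P$. Then $\langle P\rangle=1$, and Fatou's lemma shows that $P$ is a subplan. Convexity, \eqref{eq:young} and Fatou's lemma give $\cC_\sigma(P)\le v$.

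Applied to a minimizing sequence, the claim yields attainment. If \eqref{eq:lagrange} failed for $K=k$ with some $\sigma_k,P_k$, for every $k$, then \eqref{eq:coercive} would force $\langle P_k\rangle\to1$. Along a subsequence, the claim and the continuity of $F$ would give a plan with $\cC_\sigma(P)\le F(\sigma)-\eta$, which is impossible.
\end{proof}

\begin{lemma}\label{le:partial}
Let $\Sigma,\eta,K$ be as in Lemma~\ref{le:lagrange}, let $\sigma\in\Sigma$, and let $U$ be a bounded Borel set with $|U|>0$. Let $\tilde\xi,\tilde\xi'$ be independent with the laws of $\xi_{\tilde\lambda},\xi_{\tilde\lambda'}$, where $0<\lambda_0\le\tilde\lambda\le\lambda$ and $\lambda_0\le\tilde\lambda'\le\lambda'$. Let $V$ be the infimum of
\[
\int\big(\sigma\|x-y\|^2-K+\ell(P)\big)P\,d(\tilde\xi\otimes\tilde\xi')
\]
over all $P\ge0$ such that $P\,\tilde\xi\otimes\tilde\xi'$ has marginals at most $\tilde\xi|_U$ and $\tilde\xi'|_U$. Then
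\[
\E V\ge(F(\sigma)-\eta-K)|U|,\qquad {\rm Var}(V)\le C|U|,
\]
where $C$ does not depend on $U,\tilde\lambda,\tilde\lambda'$.
\end{lemma}

\begin{proof}
We can realize $\tilde\xi$ so that $\E[\tilde\xi\mid\xi]=\xi$, by thinning if $\lambda<\infty$, and likewise $\tilde\xi'$. As in \eqref{eq:mono}, it then suffices to bound the mean for $(\tilde\xi,\tilde\xi')=(\xi,\xi')$. Let $P_U$ be a measurable choice of near-minimizer, vanishing outside $U\times U$, and set
\[
P(x,y;\xi,\xi'):=\frac1{|U|}\int P_U(x-v,y-v;\xi-v,\xi'-v)\,dv,
\]
where $\xi-v$ is the translated measure. The integrand vanishes unless $v\in(x-U)\cap(y-U)$. Hence $P$ is a stationary subplan, and Jensen's inequality bounds $\Phi(P)$ by the same average of $\Phi(P_U)$. By stationarity, $|U|(\cC_\sigma(P)-K\langle P\rangle)$ is therefore at most the expected objective of $P_U$. Now apply \eqref{eq:lagrange}.

Adding an atom at $x\in U$ to $\tilde\xi$ does not increase $V$. Deleting the mass sent from that atom shows that the decrease is at most $K/\tilde\lambda$ if $\ell\ge0$. In the entropic case it is at most $\tilde\lambda^{-1}\int te^{(K-\sigma\|x-y\|^2)/t}\,\tilde\xi'(dy)$, by \eqref{eq:young}. In both cases its second moment is at most $C\tilde\lambda^{-2}$. The same applies to $\tilde\xi'$. The Poincar\'e inequality for Poisson processes \cite[Theorem~18.7]{LP} bounds the variance by the integral of these second moments against the intensities, which is at most $C|U|(1/\tilde\lambda+1/\tilde\lambda')$.
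\end{proof}

\subsection{Proof of the lower bound}
The lower bound needs neither \ref{H1} nor \ref{H2}.

\begin{theorem}[Lower bound]\label{th:lower}
For every real $I'<I$, we have $\E(I'-\cE)_+\to0$.
\end{theorem}

\begin{proof}
\emph{Step 1: Localization.} Fix $\eta>0$ and take $M,Z$ from Lemma~\ref{le:discard}. Let $G_0$ be the set where $f$ and the eigenvalues of $A$ lie in $[1/\Lambda,\Lambda]$. For large $\Lambda$,
\[
\int_{G_0}F(\sigma)\,d\mu>I'\qquad\text{and}\qquad M\mu(G_0^c)<\eta.
\]
Indeed, $A\succ0$ $\mu$-a.e.\ in the entropic case, and otherwise $M=F(0)=0$. Let $\Sigma\subset(0,\infty)$ be a compact neighborhood of the closure of $\sigma(G_0)$, and take $K$ from Lemma~\ref{le:lagrange}.

Let $\omega>0$. By Lemma~\ref{le:gap}(iii) and inner regularity, there are finitely many disjoint compact sets $U_k\subset G_0$ of positive measure, whose union $G$ satisfies $\mu(G_0\setminus G)\le\omega$, together with $f_k>0$, $A_k\succ0$ and $\rho>0$, such that
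\[
f_k\le f(x')\le(1+\omega)f_k,\qquad A_k\prec A(x')\preceq(1+\omega)A_k,\qquad \Delta(x,x')\ge\min\{\|x-x'\|^2_{A_k},\rho\}
\]
for $x'\in U_k$ and $x\in\cX$. Taking the sets small enough, we also have $\Delta\ge\|x-x'\|^2_{A_k}$ on $U_k\times U_k$. Let $\sigma_k:=f_k^{-2/d}(\det A_k)^{1/d}$. We choose $\omega$ so small that all $\sigma_k\in\Sigma$ and
\begin{equation}\label{eq:choices}
\sum_kf_k|U_k|F(\sigma_k)>I',\qquad (K+M)\omega\le\eta,\qquad M\mu(G^c)\le\eta.
\end{equation}

\emph{Step 2: Comparison with Poisson processes.} Set $\tilde\lambda:=\lambda\wedge mr^d$. If $m=\infty$, let $\alpha_k:=f_k\cL^d|_{U_k}$. Otherwise let $\tilde m:=\tilde\lambda r^{-d}$, so that $\tilde m/m\to1$, and let $N$ be an independent Poisson variable with mean $\tilde m$. Keep each $X_i\in U_k$ with $i\le N$ with probability $f_k/f(X_i)$, and let $\alpha_k$ give mass $1/\tilde m$ to each kept point. In both cases,
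\begin{equation}\label{eq:lost}
\E\big[\mu_m(U_k)-|\mu_m\wedge\alpha_k|\big]\le\omega\mu(U_k)+o(1).
\end{equation}
Define $\alpha_k'$ in the same way from the second sample. The linear map
\[
B_k:=r^{-1}f_k^{1/d}(\det A_k)^{-1/(2d)}A_k^{1/2}
\]
sends $r^{-d}\alpha_k$ to a copy of $\xi_{\tilde\lambda}$ restricted to $B_kU_k$. It satisfies $|B_kU_k|=r^{-d}f_k|U_k|$ and $r^{-2}\|z\|^2_{A_k}=\sigma_k\|B_kz\|^2$. Let $V_k$ be the corresponding variable from Lemma~\ref{le:partial}. Then
\begin{equation}\label{eq:Vk}
r^dV_k\ge f_k|U_k|\,(F(\sigma_k)-\eta-K)-o_{L^1}(1).
\end{equation}

\emph{Step 3: Decomposition of a coupling.} Let $\pi$ be any coupling in \eqref{eq:E}, and put
\[
\pi_k:=\frac{d(\mu_m\wedge\alpha_k)}{d\mu_m}(x)\,\frac{d(\mu_n'\wedge\alpha_k')}{d\mu_n'}(x')\,\pi,\qquad \pi':=\pi|_{\R^d\times G}-\sum_k\pi_k.
\]
The marginals of $\pi_k$ are at most $\alpha_k,\alpha_k'$, and $r^d\,d\pi_k/d(\alpha_k\otimes\alpha_k')\le P_\pi$ holds $\pi_k$-a.e. As $\ell$ is nondecreasing,
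\[
\int\big(r^{-2}\Delta-K+\ell(P_\pi)\big)\,d\pi_k\ge r^dV_k.
\]
Apply Lemma~\ref{le:discard} to $\pi-\sum_k\pi_k$, whose mass is $|\pi'|+\mu_n'(G^c)$. We obtain
\begin{equation}\label{eq:decomp}
\cJ(\pi)\ge\sum_kr^dV_k+K\mu_n'(G)+\int\Big(\frac{\Delta}{2r^2}-K-M\Big)d\pi'-M\mu_n'(G^c)-Z.
\end{equation}
For small $r$, the integrand in \eqref{eq:decomp} is nonnegative unless $\|x-x'\|\le Cr$. The $\pi'$-mass of such pairs is at most
\[
\sum_k\Big[\mu_m(U_k)-|\mu_m\wedge\alpha_k|+\mu_n'(U_k)-|\mu_n'\wedge\alpha_k'|+\mu_m\{0<{\rm dist}(\cdot,U_k)\le Cr\}\Big].
\]
This bound does not depend on $\pi$. By \eqref{eq:lost} and the compactness of $U_k$, its mean is at most $2\omega+o(1)$. Finally, $\mu_n'(G)\to\mu(G)\ge\sum_kf_k|U_k|$ in $L^1$. Combining \eqref{eq:choices}, \eqref{eq:Vk} and \eqref{eq:decomp} gives $\limsup\E(I'-\cE)_+\le5\eta$, and $\eta$ was arbitrary.
\end{proof}

\section{Upper bound}\label{se:upper}

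Our aim is to show that
\begin{equation}\label{eq:upper}
\sigma\in L^1(\mu)\qquad\text{and}\qquad\limsup\E\,\cE\le I.
\end{equation}
Until Section~\ref{se:conclusion} we assume $\lambda,\lambda'<\infty$. Every measure $\pi$ with marginals at most $\mu_m,\mu_n'$ then satisfies $P_\pi\le(m\wedge n)r^d\le C$, and $\Phi'$ is bounded above on this range. Hence, whenever $\pi+\pi'$ has such marginals,
\begin{equation}\label{eq:add}
\cJ(\pi+\pi')\le\cJ(\pi)+\int\Big(\frac\Delta{r^2}+C\Big)d\pi'.
\end{equation}
For a remainder coupling we therefore only need to control its mass and its transport cost.

\subsection{Auxiliary lemmas}

\subsubsection{Completion estimates}
Let $\Omega$ be a bounded connected open set with Lipschitz boundary. We use Sobolev's representation formula (see \cite{ADM} for the larger class of John domains). It provides a kernel $B:\Omega\times\Omega\to\R^d$ with $\|B(x,y)\|\le C\|x-y\|^{1-d}$ such that, for every smooth $\zeta$ on $\R^d$, the function $\zeta(y)-\int_\Omega B(x,y)\cdot\nabla\zeta(x)\,dx$ is constant on $\Omega$.

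For a finite signed measure $\alpha$ on $\Omega$ and $x\in\Omega$, define
\[
\bar\alpha(x):=\int\frac{\one_{\ball(y,r)}(x)}{|\Omega\cap\ball(y,r)|}\,\alpha(dy),\qquad J[\alpha](x):=\frac1r\int_\Omega B(x,y)\bar\alpha(y)\,dy.
\]
Functions on $\Omega$ are extended by zero. Since $|\Omega\cap\ball(y,r)|\ge r^d/C$ for $y\in\Omega$ and $r\le1$,
\begin{equation}\label{eq:kernel}
\bar\delta_y(x)\le\frac{C\one_{\ball(y,r)}(x)}{r^d},\qquad \|J[\delta_y](x)\|\le\frac C{r^d}\Big(1+\frac{\|x-y\|}r\Big)^{1-d},\qquad \|J[h\cL^d]\|_\infty\le\frac Cr\|h\|_\infty.
\end{equation}
If $\alpha(\Omega)=0$, then $\int\zeta\bar\alpha\,dx=r\int J[\alpha]\cdot\nabla\zeta\,dx$. We also set $k_r(z):=r^{-d}(1+\|z\|/r)^{-d-1}$.

The first estimate below is the familiar comparison between transport and negative Sobolev norms (cf.\ \cite{AST,Peyre,GT}). The second is its pointwise form, which will replace the regularity of $T$.

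\begin{lemma}[Completion]\label{le:flow}
Let $q\ge2$ and $\delta>0$. Let $\alpha,\alpha',g$ be positive measures on $\Omega$ with the same finite mass, such that $g\ge\delta\cL^d|_\Omega$. Put
\[
H:=\bar\alpha+\bar\alpha'+\bar g+\delta^{1-q}\big(\|J[\alpha-g]\|^q+\|J[\alpha'-g]\|^q\big).
\]
There is $\pi\in\Pi(\alpha,\alpha')$ such that, with $C=C(\Omega,q)$,
\begin{equation}\label{eq:flow1}
\int\Big(1+\frac{\|x-x'\|}r\Big)^qd\pi\le C\int H\,dx
\end{equation}
and, if $q\ge d+1$,
\begin{equation}\label{eq:flow2}
\pi(\{(x,x')\})\le Cr^d\Big(1+\frac{\|x-x'\|}r\Big)^{d+1-q}(k_r*H)(x)\qquad\text{for all }x,x'\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
For $s\in(0,1)$, the density $\rho_s:=(1-s^q)\bar\alpha+s^q\bar g$ solves the continuity equation on $\R^d$ with velocity $v_s:=-qs^{q-1}rJ[\alpha-g]/\rho_s$. On $\Omega$ we have $\rho_s\ge s^q\bar g\ge s^q\delta/C$, and therefore
\[
(1+\|v_s\|/r)^q\rho_s\le CH.
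\]
For $s\in(1,2)$, continue from $\bar g$ to $\bar\alpha'$ by the time reversal of the analogous curve. The superposition principle \cite[Theorem~8.2.1]{AGS} gives a measure $\mathbf P$ on absolutely continuous paths $\gamma:[0,2]\to\R^d$ with $\dot\gamma_s=v_s(\gamma_s)$, whose time marginals are $\rho_s$. By the definition of $\bar\alpha$ and $\bar\alpha'$, we can attach to each path points $Y,Y'$, distributed as $\alpha,\alpha'$, with $\|Y-\gamma_0\|\le r$ and $\|Y'-\gamma_2\|\le r$. Let $\pi$ be the distribution of $(Y,Y')$.

Put $\Lambda:=3+r^{-1}\int_0^2\|\dot\gamma_s\|\,ds$. For any bounded continuous $w\ge0$, Jensen's inequality gives
\[
\int\Lambda^q\min_sw(\gamma_s)\,d\mathbf P\le C\int\!\!\int_0^2w(\gamma_s)\Big(1+\frac{\|\dot\gamma_s\|}r\Big)^qds\,d\mathbf P\le C\int wH\,dx.
\]
As $1+\|Y-Y'\|/r\le\Lambda$, the choice $w=1$ gives \eqref{eq:flow1}. For \eqref{eq:flow2}, take $w=k_r(x-\cdot)$ and restrict the left-hand side to $\{Y=x,\ Y'=x'\}$, where $\min_sw(\gamma_s)\ge r^{-d}\Lambda^{-d-1}$.
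\end{proof}

\begin{lemma}[Moments of the flux]\label{le:moment}
Let $Y_1,\dots,Y_m$ be independent points of $\Omega$, let $w_i:\Omega\to[0,1]$ be measurable, and let $\alpha:=\frac1m\sum_iw_i(Y_i)\delta_{Y_i}$. Suppose that $mr^d\ge1/C_0$ and, for some $\delta\in(0,1]$ and some function $0\le u\le C_0$,
\[
\frac1m\sum_i\PP(Y_i\in\cdot)\le C_0\cL^d,\qquad \frac1m\sum_i\PP\big(Y_i\in\cdot,\ w_i(Y_i)>\delta\big)\le u\,\cL^d.
\]
Then, for $q\ge2$ and $x\in\Omega$, with $C=C(\Omega,q,C_0)$,
\[
\E\|J[\alpha-\E\alpha](x)\|^q\le C\big(\delta^q+k_r*u(x)\big).
\]
\end{lemma}

\begin{proof}
The vector $J[\alpha](x)$ is the sum of the independent vectors $V_i:=m^{-1}w_i(Y_i)J[\delta_{Y_i}](x)$. For $s\in\{2,q\}$ we have $s(d-1)\ge d+1$, because $d\ge3$. Hence \eqref{eq:kernel} gives $\|V_i\|^s\le Cm^{-1}w_i(Y_i)^sk_r(x-Y_i)$, and so $\sum_i\E\|V_i\|^s\le C(\delta^s+k_r*u(x))$. Rosenthal's inequality bounds the centered $q$-th moment by $C(\sum_i\E\|V_i\|^2)^{q/2}+C\sum_i\E\|V_i\|^q$. Since $k_r*u\le C$, the claim follows.
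\end{proof}

\subsubsection{Uniform samples on the cube}
Let $\cN(m,n,r,\sigma)$ be the value of $\E\,\cE$ when both samples are uniform on $Q$ and $\Delta$ is replaced by $\sigma\|x-x'\|^2$. Correcting boundary conditions by a smooth cutoff is also the starting point of \cite{HGT}, where the error is controlled through the stability of Kantorovich potentials. Here we use the ergodic theorem.

\begin{proposition}\label{pr:cube}
If $r\to0$, $mr^d\to\lambda$, $nr^d\to\lambda'$ and $\sigma_r\to\sigma>0$, then
\[
\limsup\cN(m,n,r,\sigma_r)\le F(\sigma).
\]
\end{proposition}

\begin{proof}
Since $\cN$ is monotone in $\sigma$ and $F$ is continuous, we may take $\sigma_r=\sigma$. We use the preceding lemmas with $\Omega=Q$. Taking $q=4$, $\delta=1$ and $g=\cL^d|_Q$ in them, and using \eqref{eq:add} with $\pi=0$, shows that $\E(\cE_+)^2\le C$. Events of vanishing probability can therefore be ignored.

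\emph{Step 1: The leading part.} Fix $\delta\in(0,1/2)$ and let $P$ be a minimizer in \eqref{eq:F}. Then $\langle\|z\|^2P+|\Phi(P)|\rangle<\infty$ by \eqref{eq:coercive} and \eqref{eq:young}. Averaging $P$ with its image under the reflection $x\mapsto-x$ of all four arguments, we may assume that
\begin{equation}\label{eq:zero}
\langle zP\rangle=0.
\end{equation}
Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1-\delta$ and $|Q\cap\{\chi<1-\delta\}|\le\delta^2$. Define $L$ by
\[
L^d:=\min\{(m-m^{2/3})/\lambda,\ (n-n^{2/3})/\lambda'\},
\]
so that $Lr\to1$. Let $\xi^L,\xi'^L,\Gamma$ be the images of $L^{-d}\xi$, $L^{-d}\xi'$ and $L^{-d}P\,\xi\otimes\xi'$ under division by $L$. Thus $\Gamma$ couples $\xi^L$ and $\xi'^L$. Let $N,N'$ be the numbers of their atoms in $Q$. Listing these atoms in random order and appending independent uniform points, we may assume that they are $X_1,\dots,X_N$ and $X_1',\dots,X'_{N'}$, where the two sequences are independent of $N,N'$. With probability tending to one, $N\le m$ and $N'\le n$. Set
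\[
\pi_{\rm lead}:=\min\{\chi(x),\chi(y)\}\,\Gamma.
\]
Its marginals are $\chi\xi^L-\tau$ and $\chi\xi'^L-\tau'$, where $\tau$ is the first marginal of $(\chi(x)-\chi(y))_+\Gamma$ and $\tau'$ is the second marginal of $(\chi(y)-\chi(x))_+\Gamma$.

Suppose that $N\le m$, $N'\le n$ and $r$ is small. Since $\chi\le1-\delta$, we have $\chi\xi^L\le\mu_m$, $\chi\xi'^L\le\mu_n'$ and $P_{\pi_{\rm lead}}(x,y)\le P(Lx,Ly)$. Hence
\[
\cJ(\pi_{\rm lead})\le W:=\int\min\{\chi(x),\chi(y)\}\Big(\frac{\sigma\|x-y\|^2}{r^2}+\ell(P(Lx,Ly))\Big)d\Gamma.
\]
By \eqref{eq:mecke} and dominated convergence, $\E W\to F(\sigma)\int\chi$. Moreover,
\[
|W|\le2L^{-d}\int_{LQ\times\R^d}\big(\sigma\|z\|^2P+|\Phi(P)|\big)\,d(\xi\otimes\xi').
\]
This is at most a constant times an average of identically distributed integrable variables, so the variables $W$ are uniformly integrable.

\emph{Step 2: The cutoff error.} We claim that
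\begin{equation}\label{eq:cutoff}
\|J[\tau-\tau']\|_{L^2(Q)}\to0\quad\text{in probability}.
\end{equation}
Let $G:=(\bar\tau-\bar\tau')/r$, so that $J[\tau-\tau'](x)=\int B(x,y)G(y)\,dy$. For $y\in Q$ and $U:=\ball(Ly,2)$, the Lipschitz continuity of $\chi$ and the Cauchy--Schwarz inequality give
\[
\frac{\bar\tau(y)}r\le C\int_{U\times\R^d}\|z\|P\,d(\xi\otimes\xi')\le C\,\xi(U)^{1/2}\Big(\int_{U\times\R^d}\|z\|^2P\,d(\xi\otimes\xi')\Big)^{1/2}.
\]
The same argument applies to $\tau'$. As $\xi(U)$ has moments of all orders, H\"older's inequality yields
\begin{equation}\label{eq:Gmom}
\sup_{y\in Q}\E|G(y)|^s\le C_s\quad\text{for }1\le s<2,\qquad \E(|\tau|+|\tau'|)\le Cr.
\end{equation}
For $\zeta\in C_c^\infty(Q)$,
\[
\int\zeta G\,dy=\frac1r\int\big[\zeta(x)(\chi(x)-\chi(y))_+-\zeta(y)(\chi(y)-\chi(x))_+\big]\,d\Gamma+O(|\tau|+|\tau'|).
\]
The bracket equals $\zeta(x)\nabla\chi(x)\cdot(x-y)$ up to an error that is at most $C\min\{\|x-y\|,\|x-y\|^2\}$ and vanishes unless $x\in Q$ or $y\in Q$. By \eqref{eq:mecke}, this error contributes at most $C\langle P\|z\|\min\{1,\|z\|/L\}\rangle\to0$ in $L^1(\PP)$. The main term is
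\[
-\frac1{Lr}\,L^{-d}\int(\zeta\nabla\chi)(x/L)\cdot\mathbf v(dx),\qquad \mathbf v(dx):=\xi(dx)\int(y-x)P(x,y)\,\xi'(dy).
\]
The vector measure $\mathbf v$ is stationary, has integrable total variation on $Q$, and has mean zero by \eqref{eq:zero}. The pair $(\xi,\xi')$ is ergodic, so the mean ergodic theorem gives $L^{-d}\mathbf v(LQ')\to0$ in $L^1(\PP)$ for every cube $Q'$. Approximating $\zeta\nabla\chi$ uniformly by step functions, we conclude that $\E|\int\zeta G|\to0$.

By \eqref{eq:Gmom} with $s=1$, this extends to all $\zeta\in L^1(Q)$, in particular to the components of $B(x,\cdot)$. Bounded convergence then gives $\E\|J[\tau-\tau']\|_{L^1}\to0$. Now choose $s<2<s'$ with $1/s-1/s'<1/d$. Young's convolution inequality gives $\|J[\tau-\tau']\|_{L^{s'}}\le C\|G\|_{L^s}$, which is bounded in probability by \eqref{eq:Gmom}. Interpolation proves \eqref{eq:cutoff}.

\emph{Step 3: Completion.} On $\{N\le m,\ N'\le n\}$, the remaining marginals are $\alpha=\alpha_0+\tau$ and $\alpha'=\alpha_0'+\tau'$, where
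\[
\alpha_0:=\mu_m-\chi\xi^L=\frac1m\sum_{i\le m}w_i(X_i)\delta_{X_i},\qquad w_i:=1-\frac{m}{\lambda L^d}\,\chi\,\one_{\{i\le N\}}\in[0,1],
\]
and $\alpha_0'$ is defined likewise. Given $N$, the mean of $\alpha_0$ has density $g_0:=1-\kappa\chi$, where $\kappa:=N/(\lambda L^d)$. We have $w_i\le\delta$ if $i\le N$ and $\chi=1-\delta$. Thus Lemma~\ref{le:moment} applies conditionally with $u=\one_{\{\chi<1-\delta\}}+1-N/m$ on $Q$, and gives
\[
\E\big[\one_{\{N\le m\}}\|J[\alpha_0-g_0]\|_{L^2}^2\big]\le C\delta^2+o(1).
\]
The same holds for the primed quantities. In this step, $C$ does not depend on $\delta$.

Let $e:=|\alpha_0|-\int_Qg_0$. The variables $\kappa-1$, $\kappa'-1$ and $e$ are $O_\PP(r^{d/2})$, hence $o_\PP(r)$ as $d\ge3$. Therefore the event
\[
\cG:=\big\{N\le m,\ N'\le n,\ |\kappa-1|+|\kappa'-1|+|e|\le\delta r,\ \|J[\tau-\tau']\|_{L^2}\le\delta\big\}
\]
has probability tending to one. On $\cG$, the measure $g:=(g_0+e)\cL^d|_Q+\tau$ is at least $\frac\delta2\cL^d|_Q$. It has the same mass as $\alpha$ and $\alpha'$, which is at most $C\delta+|\tau|$. Moreover,
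\[
\alpha-g=(\alpha_0-g_0)-e,\qquad \alpha'-g=(\alpha_0'-g_0')+(g_0'-g_0-e)+(\tau'-\tau).
\]
By the above bounds and \eqref{eq:kernel}, the function $H$ of Lemma~\ref{le:flow} with $q=2$ satisfies $\E[\one_\cG\int H]\le C\delta+o(1)$. By \eqref{eq:add} and \eqref{eq:flow1}, $\cE\le W+C\int H$ on $\cG$. Hence $\limsup\E\,\cE\le F(\sigma)\int\chi+C\delta$, and we let $\delta\to0$.
\end{proof}

\subsection{Proof of the upper bound under (H1)}
Let $\varphi$ be as in Lemma~\ref{le:gap}(i) and put $\zeta(x):=x+\nabla\varphi(x)$. Under \ref{H1}, $\zeta\in L^q(\mu)$. For $\mu$-a.e.\ $x,x'$,
\begin{equation}\label{eq:sym}
\Delta(x,x')+\Delta(x',x)\le2(x-x')\cdot(\nabla\varphi(x)-\nabla\varphi(x'))\le\tfrac12\|\zeta(x)-\zeta(x')\|^2.
\end{equation}

\begin{lemma}\label{le:crude}
Assume \ref{H1} and let $\mu(U)>0$. If $\alpha,\alpha'$ are the empirical measures of independent samples of sizes $k,k'\ge1$ from $\mu|_U/\mu(U)$, then
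\[
\E\inf_{\pi\in\Pi(\alpha,\alpha')}\int\Delta\,d\pi\le C\mu(U)^{-2/q}(k\wedge k')^{-2/d},
\]
where $C$ does not depend on $U$.
\end{lemma}

\begin{proof}
By \eqref{eq:sym}, the infimum is at most $\frac12W_2^2(\zeta_\#\alpha,\zeta_\#\alpha')$, where $W_2$ is the quadratic Wasserstein distance. For $d\ge5$ and $q>2d/(d-2)$, the empirical measure $\rho_k$ of any law $\rho$ satisfies $\E W_2^2(\rho_k,\rho)\le C(\int\|x\|^qd\rho)^{2/q}k^{-2/d}$; see \cite[Theorem~1]{FG} and \cite{DSS}. Apply this to $\rho=\zeta_\#(\mu|_U)/\mu(U)$ and use the triangle inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper} under \ref{H1}]
Lemma~\ref{le:crude} with $U=\R^d$ and Theorem~\ref{th:lower} with $t=0$ show that $\sigma\in L^1(\mu)$. For the second assertion we use a dyadic construction as in \cite{BB,DSS}.

Let $G_0$ be the set where $\|x\|$, $\|\zeta\|$, $f$, $1/f$ and $\|A\|$ are at most $\Lambda$, and let $\omega>0$. By Lemma~\ref{le:gap}(ii) and Egorov's theorem, there are finitely many disjoint Borel sets $U_k\subset G_0$, $k\ge1$, with $\mu(G_0\setminus\bigcup_kU_k)\le\omega$, and matrices $A_k$, such that
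\[
A\prec A_k\preceq A+\omega\,{\rm Id}\ \text{ on }U_k,\qquad \Delta(x,x')\le\|x-x'\|^2_{A_k}\ \text{ on }U_k\times U_k.
\]
Let $U_0$ be the complement of their union, and fix $L\ge1$. For $k\ge1$, take nested dyadic grids of parallelepipeds that are cubes of side $2^jLr$, $j\ge0$, for the norm $\|\cdot\|_{A_k}$, ending with a single cube of bounded size that contains $U_k$. The \emph{cells of level $j$} are the intersections of these cubes with $U_k$. For a set $R$, call $\pi$ \emph{proportional on $R$} if its marginals are multiples of $\mu_m|_R$ and $\mu_n'|_R$ and its mass is $\mu_m(R)\wedge\mu_n'(R)$.

\emph{Step 1: The leading part.} For each cell $R\subset U_k$ of level zero, minimize $\cJ$, with $\Delta$ replaced by $\|x-x'\|^2_{A_k}$, over the measures proportional on $R$. Let $W_R$ be the minimum, and let $\pi_{\rm lead}$ be the sum of the minimizers. Then $\cJ(\pi_{\rm lead})\le\sum_RW_R$.

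Fix $k$ and a Lebesgue point $x$ of $f\one_{U_k}$. Map the cube of level zero containing $x$ affinely onto $Q$, and let $R$ be its cell. The images of the two samples in $R$ converge in total variation to independent uniform Poisson processes on $Q$. Their numbers of points $N,N'$ have means $\lambda v,\lambda'v$, where $v=v(x):=L^d(\det A_k)^{-1/2}f(x)\one_{U_k}(x)$. The quantity $r^{-d}W_R$ is a function of the rescaled points and of $(mr^d,nr^d)$, is continuous in the latter, and is bounded by a polynomial in the numbers of points. Hence $r^{-d}\E W_R$ is uniformly bounded and converges to
\[
\gamma_L(v):=\E\big[w\,\cN(N,N',\varrho,L^2\varrho^2)\big],\qquad w:=\frac N\lambda\wedge\frac{N'}{\lambda'},\qquad \varrho^{-d}:=\frac N\lambda\vee\frac{N'}{\lambda'},
\]
where the integrand is zero if $w=0$. A cube of level zero has volume $(Lr)^d(\det A_k)^{-1/2}$, so bounded convergence gives
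\[
\sum_{R\subset U_k}\E W_R\longrightarrow\int_{U_k}\frac{\gamma_L(v(x))}{v(x)}\,d\mu(x).
\]

Suppose that $L\to\infty$ and $L^2v^{-2/d}\to s\in(0,\infty)$. Except on an event of probability at most $Ce^{-v^{1/3}/C}$, both $N/(\lambda v)$ and $N'/(\lambda'v)$ lie within $v^{-1/3}$ of $1$. On the exceptional event, the integrand in $\gamma_L$ is at most $w(dL^2+C)$. Thus Proposition~\ref{pr:cube} gives $\limsup\gamma_L(v)/v\le F(s)$. On $U_k$, the number $L^2v^{-2/d}=f^{-2/d}(\det A_k)^{1/d}$ ranges in a compact subset of $(0,\infty)$. Hence $\gamma_L(v)/v$ is uniformly bounded above for large $L$, and Fatou's lemma yields
\begin{equation}\label{eq:leadH1}
\limsup_{L\to\infty}\limsup_{r\to0}\E\,\cJ(\pi_{\rm lead})\le\sum_{k\ge1}\int_{U_k}F\big(f^{-2/d}\det(A+\omega\,{\rm Id})^{1/d}\big)\,d\mu.
\end{equation}

\emph{Step 2: Completion.} We add three measures and bound their contributions by \eqref{eq:add}.

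First, for $j=1,2,\dots$ in turn, couple as much of the remaining mass as possible inside each cell of level $j$. After level $j$, the mass left in a cell $R$ of that level is $|\mu_m(R)-\mu_n'(R)|$, whose mean is at most $Cr^{d/2}\mu(R)^{1/2}$. There are at most $C(2^jLr)^{-d}$ such cells. By the Cauchy--Schwarz inequality, the mean mass coupled at level $j+1$ is at most $C(2^jL)^{-d/2}$. The total contribution is thus at most $C\sum_j(2^jL)^{2-d/2}\le CL^{2-d/2}$, where $C$ depends on the sets $U_k$ but not on $L$.

Second, on $U_0$ use the proportional measure with least transport cost. Condition on the numbers of sample points in $U_0$, and apply Lemma~\ref{le:crude} and Jensen's inequality. The contribution is at most $C\mu(U_0)^{1-2/d-2/q}$, where the exponent is positive and $C$ does not depend on the partition.

Third, couple the rest arbitrarily. Its mass is at most $\sum_{k\ge0}|\mu_m(U_k)-\mu_n'(U_k)|$, which has mean $O(r^{d/2})$. By \eqref{eq:sym}, $\Delta(x,x')\le\|\zeta(x)\|^2+\|\zeta(x')\|^2$. Now $\zeta$ is bounded outside $U_0$, and on $U_0$ the remaining marginals are multiples of $\mu_m|_{U_0}$ and $\mu_n'|_{U_0}$, with factors depending only on the numbers of points. The contribution is therefore $O(r^{d/2-2})=o(1)$.

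Let $r\to0$ and then $L\to\infty$. We find that $\limsup\E\,\cE$ is at most the right-hand side of \eqref{eq:leadH1} plus $C\mu(U_0)^{1-2/d-2/q}$. Letting $\omega\to0$ and then $\Lambda\to\infty$ gives \eqref{eq:upper} by dominated convergence.
\end{proof}

\subsection{Proof of the upper bound under (H2)}

\begin{proof}[Proof of \eqref{eq:upper} under \ref{H2}]
We are in case (b). Let $\varphi,S$ be as in Lemma~\ref{le:gap}(i), and let $D^2\varphi$ be the distributional Hessian. The matrix-valued measure $\cA:=D^2\varphi+S\cL^d$ on $\Omega$ has absolutely continuous part $A$ and the same singular part as $D^2\varphi$. Thus $0\preceq\cA\preceq D^2\varphi$. In particular $A\in L^1(\Omega)$, and so $\sigma\in L^1(\mu)$.

For every open cube $O\subset\Omega$,
\begin{equation}\label{eq:taylor}
\int_{O\cap(O-z)}\Delta(x+z,x)\,dx\le z\cdot\cA(O)z+o(\|z\|^2)\qquad\text{as }z\to0.
\end{equation}
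Indeed, if $\varphi$ is smooth, then $\Delta_\varphi(x+z,x)=2\int_0^1(1-s)\,z\cdot\nabla^2\varphi(x+sz)z\,ds$, and its integral over $O\cap(O-z)$ is at most $z\cdot D^2\varphi(O)z$. This bound extends to general $\varphi$ by mollification and Fatou's lemma. Then \eqref{eq:taylor} follows from Lemma~\ref{le:gap}(i) and $|O\setminus(O-z)|\to0$.

Since $\Omega$ is Lipschitz, $\nabla\varphi|_\Omega$ has an extension $W\in BV(\R^d;\R^d)$ whose variation measure $|DW|$ does not charge $\partial\Omega$; see \cite[Definition~3.20 and Proposition~3.21]{AFP}. Let $\mathfrak m:=|DW|+\cL^d|_\Omega$.

\emph{Step 1: Choice of a grid.} Let $h\in(0,1)$. For an open axis-parallel cube $O\subset\Omega$ of side $h$, set
\[
f_O:=(1-h)\inf_Of,\qquad A_O:=\frac{\cA(O)}{|O|}+h\,{\rm Id},\qquad \sigma_O:=f_O^{-2/d}(\det A_O)^{1/d}.
\]
Let $O(x)$ be the cube of side $h$ centered at $x$, and let $\Omega_h:=\{x:O(x)\subset\Omega\}$. By differentiation of measures, $\sigma_{O(x)}\to\sigma(x)$ a.e.\ as $h\to0$. The function $\varphi_h(x):=h^{-d}\int_{O(x)}\varphi+h\|x\|^2/2$ is strictly convex. Its gradient is locally Lipschitz, and is bounded on $\Omega$ uniformly in $h$. Since $A_{O(x)}\preceq\nabla^2\varphi_h(x)$ a.e., the area formula gives
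\[
\int_{\Omega_h}\det A_{O(x)}\,dx\le|\nabla\varphi_h(\Omega)|\le C.
\]
Thus $\sigma_{O(\cdot)}$ is bounded in $L^d$. By \eqref{eq:Fbounds}, the positive parts of $F(\sigma_{O(\cdot)})$ are uniformly integrable, and Fatou's lemma gives
\begin{equation}\label{eq:Ih}
\limsup_{h\to0}I_h\le I,\qquad I_h:=\int_{\Omega_h}f_{O(x)}F(\sigma_{O(x)})\,dx.
\end{equation}
For a translate of the grid of side $h$, let $\mathcal O$ be the family of its open cubes contained in $\Omega$. The average of $\sum_{O\in\mathcal O}|O|f_OF(\sigma_O)$ over all translates is $I_h$. For almost every translate, the faces are $\mathfrak m$-null. We fix a translate with null faces such that
\begin{equation}\label{eq:grid}
\sum_{O\in\mathcal O}|O|f_OF(\sigma_O)\le I_h.
\end{equation}

\emph{Step 2: Cells and labels.} Let $h'>0$ and $M_O:=h'A_O^{-1/2}$. Let $\Theta$ be uniform on $Q$ and independent of the samples. The \emph{cells} of $O\in\mathcal O$ are the sets $R=v+M_OQ$, with $v\in M_O(\mathbb Z^d+\Theta)$, that are contained in $O$. Let $h'':=\max_O{\rm diam}(M_OQ)$. By \eqref{eq:taylor}, if $h'$ is small enough,
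\begin{equation}\label{eq:taylor2}
\int_{O\cap(O-z)}\Delta(x+z,x)\,dx\le|O|\,\|z\|^2_{A_O}\qquad\text{for }O\in\mathcal O,\ \|z\|\le h''.
\end{equation}
Let $f_*$ equal $f_O$ on the cells of $O$ and $0$ outside all cells, and let $u:=f-f_*\ge hf$. For every value of $\Theta$,
\begin{equation}\label{eq:u}
u\le\omega(h)+\|f\|_\infty\one_{\Gamma},\qquad \Gamma:=\overline\Omega\setminus\bigcup_{O\in\mathcal O}\{x\in O:{\rm dist}(x,\partial O)>h''\},
\end{equation}
almost everywhere, where $\omega(h)\to0$ as $h\to0$ by the continuity of $f$. Let $\psi$ be a bounded, uniformly continuous majorant of $\omega(h)+\|f\|_\infty\one_\Gamma$ on $\R^d$.

Given $\Theta$, generate each sample point by first drawing a label. With probability $s_R:=f_O|R|$ the label is the cell $R\subset O$, and the point is then uniform on $R$. With probability $\int u\ge h$ the label is $0$, and the point has density $u/\int u$. Let $\cG$ be the event that all label counts are within $m^{3/5}$ of their means in the first sample, and within $n^{3/5}$ in the second. By Hoeffding's inequality, $\PP(\cG^c\mid\Theta)$ decays faster than every power of $r$, uniformly in $\Theta$. Since $\cE\le Cr^{-2}$, we can ignore $\cG^c$.

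Fix $\delta\in(0,1/2)$. From now on, $C$ does not depend on $\delta,h,h',\psi$, and $C_\delta$ may depend on $\delta$ but not on the other three. Terms $o(\cdot)$ refer to $r\to0$ with these parameters fixed, and are uniform in $\Theta$ and in the labels on $\cG$.

\emph{Step 3: The leading part.} For each cell $R\subset O$, \emph{select} the first $m_R:=\lfloor ms_R-m^{3/5}\rfloor$ and $n_R:=\lfloor ns_R-n^{3/5}\rfloor$ points with label $R$ from the two samples. Set
\[
r_R:=rs_R^{-1/d},\qquad \theta_O:=\frac{|\{v:v+M_OQ\subset O\}|}{|O|}.
\]
Then $m_Rr_R^d\to\lambda$ and $n_Rr_R^d\to\lambda'$, and the numbers $m_R,n_R,r_R$ are the same for all cells of $O$. Map the selected points to $Q$, take an optimal coupling $\hat\pi_R$ for the problem defining $\cN(m_R,n_R,r_R,\sigma_O/\theta_O)$, and let $\pi_R$ be its image in $R\times R$. We use the same measurable rule for all cells of $O$, so that the conditional mean $\vartheta$ of $\hat\pi_R$ does not depend on $R$, $\Theta$ or the labels. Define
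\[
\pi_{\rm lead}:=(1-\delta)\sum_Rs_R\pi_R.
\]
For small $r$, its marginals are at most $\mu_m,\mu_n'$, and $(1-\delta)s_R\,mnr^d\le m_Rn_Rr_R^d$. By the last inequality, the penalty of $\pi_{\rm lead}$ on $R\times R$ is at most $(1-\delta)s_R$ times that of $\hat\pi_R$.

Averaging over $\Theta$ gives $\E\sum_{R\subset O}s_R=\theta_O|O|f_O$ and, by \eqref{eq:taylor2},
\begin{align*}
\E\sum_{R\subset O}s_R\int\frac\Delta{r^2}\,d\pi_R
&=\frac{f_O}{r^2}\int\!\!\int_{\{v+M_OQ\subset O\}}\Delta(v+M_Oy,v+M_Oy')\,dv\,\vartheta(dy,dy')\\
&\le|O|f_O\,\frac{h'^2}{r^2}\int\|y-y'\|^2\,d\vartheta.
\end{align*}
Here the couplings are defined on $\cG^c$ using auxiliary uniform points, which changes expectations by $o(1)$. As $h'^2/r^2=\sigma_O/r_R^2$, Proposition~\ref{pr:cube} yields
\begin{equation}\label{eq:leadH2}
\limsup_{r\to0}\E[\one_\cG\cJ(\pi_{\rm lead})]\le(1-\delta)\sum_{O\in\mathcal O}\theta_O|O|f_OF(\sigma_O/\theta_O).
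\end{equation}

\emph{Step 4: A pointwise bound for the remainder.} In this step and the next, condition on $\Theta$ and on labels in $\cG$. The sample points are then independent. The remaining marginals are
\[
\alpha=\frac1m\sum_iw_i\delta_{X_i},\qquad\alpha'=\frac1n\sum_jw_j'\delta_{X_j'},
\]
with deterministic weights that lie in $[0,\delta]$ for selected points and equal $1$ otherwise. Since $d\ge3$, both $m^{-2/5}$ and $n^{-2/5}$ are $o(r)$. By the definition of $\cG$, the measure $\frac1m\sum_i\PP(X_i\in\cdot)$ thus has density $f+o(r)$, uniformly on $\Omega$. The part due to unselected points has density $u+o(r)$. The same holds for the second sample. Consequently $g:=\E\alpha$ and $\E\alpha'$ both have density $u+\delta f_*+o(r)$, and
\[
\delta/C\le g\le C\delta+\psi\ \text{ on }\Omega,\qquad \|J[\E\alpha'-g]\|_\infty=o(1).
\]
The measures $\alpha,\alpha',g$ have the same mass, which is at most $\delta+\int\psi\,d\mathfrak m$.

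Let $\pi_{\rm rem}$ and $H$ be given by Lemma~\ref{le:flow} with $q=2d+4$ and with $\delta/C$ in place of $\delta$. Uniform continuity gives $k_r*\psi\le C\psi+o(1)$. Hence Lemma~\ref{le:moment} shows that $\E H\le C\delta+C_\delta\psi$ for small $r$. By \eqref{eq:kernel}, moving the point $X_i$ changes $\bar\alpha$ and $J[\alpha]$ by at most $Cw_i$ in the supremum norm, and similarly for $X_j'$. Replacing these two points by independent copies, we deduce that
\[
\E[H(y)\mid X_i,X_j']\le C\delta+C_\delta\big(\psi(y)+\one_{\{w_i=1\}}+\one_{\{w_j'=1\}}\big),\qquad y\in\Omega.
\]
Insert this into \eqref{eq:flow2} at the atom $(X_i,X_j')$, integrate against the laws of $X_i$ and $X_j'$, and sum over $i,j$. Since $mnr^d\le Cr^{-d}$, we obtain for small $r$
\begin{equation}\label{eq:pointwise}
\E\pi_{\rm rem}(dx,dx')\le\frac{\Psi(x)+\Psi(x')}{r^d\,(1+\|x-x'\|/r)^{d+3}}\,dx\,dx',\qquad \Psi:=C\delta+C_\delta\psi.
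\end{equation}

\emph{Step 5: The cost of the remainder.} On $\Omega\times\Omega$ we have
\[
\Delta(x,x')\le\Delta_\varphi(x,x')\le2\|x-x'\|\,\|W(x)-W(x')\|.
\]
Moreover,
\[
\int\Psi(x)\|W(x+rz)-W(x)\|\,dx\le r\|z\|\int_0^1\!\!\int\Psi(y-srz)\,|DW|(dy)\,ds,
\]
as is clear for smooth $W$ and follows in general by mollification. With \eqref{eq:pointwise} and symmetry in $x,x'$, this gives
\[
\E\int\frac\Delta{r^2}\,d\pi_{\rm rem}\le C\int\frac{dz}{(1+\|z\|)^{d+1}}\int_0^1\!\!\int\Psi(y-srz)\,|DW|(dy)\,ds\longrightarrow C\int\Psi\,d|DW|.
\]
Combining this with the bound on the mass of $\pi_{\rm rem}$, \eqref{eq:add} and \eqref{eq:leadH2}, we arrive at
\[
\limsup_{r\to0}\E\,\cE\le(1-\delta)\sum_{O\in\mathcal O}\theta_O|O|f_OF(\sigma_O/\theta_O)+C\delta+C_\delta\int\psi\,d\mathfrak m.
\]
As $\Gamma$ is compact, we can let $\psi$ decrease to $\omega(h)+\|f\|_\infty\one_\Gamma$. Next let $h'\to0$. Then $\theta_O\to1$ and, since the faces of the grid are $\mathfrak m$-null, $\mathfrak m(\Gamma)$ decreases to a limit that is at most $\mathfrak m\{{\rm dist}(\cdot,\partial\Omega)\le\sqrt d\,h\}$. By \eqref{eq:grid},
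\[
\limsup_{r\to0}\E\,\cE\le(1-\delta)I_h+C\delta+C_\delta\big(\omega(h)+\mathfrak m\{{\rm dist}(\cdot,\partial\Omega)\le\sqrt d\,h\}\big).
\]
Now let $h\to0$, using \eqref{eq:Ih} and $\mathfrak m(\partial\Omega)=0$, and finally let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{se:conclusion}

We have shown that $\sigma\in L^1(\mu)$, so $I$ is finite, and we have proved \eqref{eq:upper} for finite intensities. If $\lambda=\infty$, replace $m$ by $\lfloor\Lambda r^{-d}\rfloor$, and if $\lambda'=\infty$, do the same for $n$. By \eqref{eq:mono}, the finite case and Lemma~\ref{le:F}(ii),
\[
\limsup\E\,\cE\le\int F\big((1+\theta)^2\sigma\big)\,d\mu+C_\theta\Lambda^{-2/d}\int\sigma\,d\mu.
\]
Letting $\Lambda\to\infty$ and then $\theta\to0$ gives \eqref{eq:upper} in general. Theorem~\ref{th:lower} gives $\E(I-\cE)_+\to0$. Since $|\cE-I|=\cE-I+2(I-\cE)_+$, we conclude that $\cE\to I$ in $L^1$ for each fixed $t$.

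It remains to replace $t$ by $t_r:=\eps r^{-D}\to t$. Write $\cE_t$ to show the dependence on $t$, which is concave. If $t>0$, concavity gives
\[
|\cE_{t_r}-\cE_t|\le C|t_r-t|\,\big(|\cE_{t/2}|+|\cE_t|+|\cE_{2t}|\big).
\]
If $t=0$, then $\lambda\wedge\lambda'<\infty$, so $P_\pi\le C$ and
\[
(1-t_r)\cE_0+t_r\cE_1\le\cE_{t_r}\le\cE_0+Ct_r.
\]
In both cases $\cE_{t_r}-\cE_t\to0$ in $L^1$. As $\cE_{t_r}$ is the quotient in \eqref{eq:main}, the proof is complete.\qed

\section{Omitted proofs}\label{se:omitted}

\begin{proof}[Proof of Lemma~\ref{le:F}]
(i) For $\lambda=\lambda'=\infty$, a stationary plan is a probability density $\kappa(z)$. By convexity, $\int(\sigma\|z\|^2\kappa+\Phi(\kappa))\,dz$ is minimized by the density satisfying the first-order condition. For $p=1$ this is $(\sigma/\pi t)^{d/2}e^{-\sigma\|z\|^2/t}$, which gives the stated value. For $p>1$, the substitution $z=(t/\sigma)^{1/D}z'$ reduces the problem to $\sigma=t=1$. The minimizer is then the Barenblatt profile $(C-\|z\|^2/p)_+^{1/(p-1)}$, whose energy is computed in \cite{CGN}.

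(ii) Let $\lambda<\infty$. If $P$ is a plan for $(\lambda,\lambda')$, then $\E[P(x,y;\xi+\delta_x/\lambda,\xi')\mid\xi']$ is a plan for $(\infty,\lambda')$ by the Mecke formula. Jensen's inequality gives the first bound.

For $d\ge3$, \cite{HS} provides an equivariant coupling of a Poisson process and Lebesgue measure with finite mean quadratic cost per unit volume. By scaling, there is a stationary plan $P_0$ for $(\lambda,\infty)$ with $\langle\|z\|^2P_0\rangle\le C_d\lambda^{-2/d}$. Given a plan $P$ for $(\infty,\lambda')$ with finite cost, define
\[
\tilde P(x,y):=\int P_0(x,v;\xi)\,P(v,y;\xi')\,dv.
\]
This is a plan for $(\lambda,\lambda')$. Since $\int P_0(x,v)\,dv=1=\int P_0(x,v)\,\xi(dx)$, Jensen's inequality gives $\int\Phi(\tilde P(x,y))\,\xi(dx)\le\int\Phi(P(v,y))\,dv$. The second bound now follows from \eqref{eq:mecke} and
\[
\|x-y\|^2\le(1+\theta)\|v-y\|^2+(1+\theta^{-1})\|x-v\|^2.
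\]

(iii) Say $\lambda<\infty$. Let $P$ be a minimizer from Lemma~\ref{le:lagrange}, whose proof uses only (i) and (ii). Let $\kappa(z)$ be the mean of $P$ given $z$ under $\mathbb M$. If $F_{t,\lambda,\lambda'}(\sigma)=F_{t,\infty,\infty}(\sigma)$, the strict convexity of $\Phi$ forces $P=\kappa(z)$ a.e. The marginal constraint then gives $\int\kappa(-x)\,\xi(dx)=1$ almost surely. This is impossible, because that variable has variance $\lambda^{-1}\int\kappa^2>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:gap}]
(i) Case (a) is the Fenchel identity $\varphi(x')+\varphi^*(T(x'))=x'\cdot T(x')$. In case (b), choose $\Lambda$ with $\nabla^2_{xx}c\preceq2\Lambda\,{\rm Id}$. Then $\varphi:=(\Lambda\|\cdot\|^2-a)/2$ is finite and convex. Since $\Delta(\cdot,x')$ attains its minimum $0$ at $x'$, we have $\nabla a(x')=\nabla_xc(x',T(x'))$. Therefore $\Delta-\Delta_\varphi$ is the remainder in the first-order Taylor expansion at $x'$ of the concave function $c(\cdot,T(x'))-\Lambda\|\cdot\|^2$. This gives the claim with $S(x'):=\frac12\nabla^2_{xx}c(x',T(x'))-\Lambda\,{\rm Id}$.

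(ii) This follows from (i) and Alexandrov's theorem.

(iii) By (ii), the bound holds for $x$ near $x'$. In case (a) it extends to all $x$, because $\Delta(\cdot,x')$ is convex and vanishes at $x'$. In case (b), by compactness it suffices to show that $x'$ is the only zero of $\Delta(\cdot,x')$ in $\cX$. If $b$ is differentiable at $y=T(x')$, every such zero $x$ satisfies $\nabla_yc(x,y)=\nabla b(y)$, and the twist condition gives $x=x'$. As $b$ is Lipschitz, it remains to show that $T^{-1}(N)\cap\{A\succ0\}$ is null whenever $N$ is null. If $A(x')\succ0$ and (ii) holds at $x'$, there is $k\in\mathbb N$ such that
\[
k^{-1}\|x-x'\|^2\le\Delta(x,x')+\Delta(x',x)\le C\|x-x'\|\,\|T(x)-T(x')\|
\]
for all $x$ in the domain of $T$ with $\|x-x'\|\le1/k$. The second inequality holds because the middle term equals $c(x,T(x'))+c(x',T(x))-c(x,T(x))-c(x',T(x'))$. Thus, up to a null set, $\{A\succ0\}$ is a countable union of sets on which $T$ has a Lipschitz inverse. The claim follows.

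(iv) At $\mu$-a.e.\ point, $T$ is continuous and $\nabla a$ is differentiable, relative to their domains. The identity $\nabla a=\nabla_xc(\cdot,T)$ and the implicit function theorem show that $T$ is approximately differentiable there, with $2A=-\nabla^2_{xy}c\,\nabla T$. Since $b$ is differentiable $\nu$-a.e., the twist condition makes $T$ injective outside a $\mu$-null set. The change of variables formula for injective, approximately differentiable maps \cite[Lemma~5.5.3]{AGS} gives $f_\mu=(f_\nu\circ T)\,|\det\nabla T|$ $\mu$-a.e., and \eqref{eq:jac} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:stat}]
Theorem~\ref{th:main} with $\eps=0$, $p=2$ and $r=N^{-1/d}$ gives
\begin{equation}\label{eq:lin}
\OT(\mu_m,\nu_n)-\OT(\mu,\nu)=\int a\,d(\mu_m-\mu)+\int b\,d(\nu_n-\nu)+\mathfrak b\,N^{-2/d}+o_{L^1}(N^{-2/d}).
\end{equation}
Taking expectations proves (i). If $d=4$, then \ref{H2} holds and $a,b$ are bounded on the supports, so (ii) follows from the central limit theorem.

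For $d\ge5$, \ref{H2} implies \ref{H1}, and $a\in L^s(\mu)$, $b\in L^s(\nu)$ for $s:=\min\{2,q/2\}$. This is clear in case (b). In case (a), the affine minorants of $\varphi,\varphi^*$ and the Fenchel identity give $|a(x)|+|b(T(x))|\le C(1+\|x\|^2+\|T(x)\|^2)$. By the von Bahr--Esseen inequality, the two integrals in \eqref{eq:lin} are $O(N^{1/s-1})$ in $L^1$. Since $1-1/s>2/d$, this proves (iii).

For (iv), apply \eqref{eq:lin} also to the two halves. Their linear terms average to the linear term of the full sample, and their deterministic terms equal $2^{2/d}\mathfrak b\,N^{-2/d}$. Hence $\widehat\OT$ satisfies \eqref{eq:lin} with $0$ in place of $\mathfrak b$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADM} G.~Acosta, R.~G. Dur\'an, and M.~A. Muschietti. Solutions of the divergence operator on John domains. \emph{Adv. Math.}, 206, 2006.
\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
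\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, second edition, 2008.
\bibitem{AST} L.~Ambrosio, F.~Stra, and D.~Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields}, 173, 2019.
\bibitem{BB} F.~Barthe and C.~Bordenave. Combinatorial optimization over two random point sets. In \emph{S\'eminaire de Probabilit\'es XLV}. Springer, 2013.
\bibitem{CGN} C.~Cardoso-Perell\'o, A.~Gonz\'alez-Sanz, and M.~Nutz. Sharp asymptotics for regularized optimal transport. arXiv:2607.18191, 2026.
\bibitem{CPT} G.~Carlier, P.~Pegon, and L.~Tamanini. Convergence rate of general entropic optimal transport costs. \emph{Calc. Var. Partial Differential Equations}, 62, 2023.
\bibitem{CRLVP} L.~Chizat, P.~Roussillon, F.~L\'eger, F.-X. Vialard, and G.~Peyr\'e. Faster Wasserstein distance estimation with the Sinkhorn divergence. \emph{Adv. Neural Inf. Process. Syst.}, 33, 2020.
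\bibitem{dBGL} E.~del Barrio, A.~Gonz\'alez-Sanz, and J.-M. Loubes. Central limit theorems for general transportation costs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 60, 2024.
\bibitem{survey} E.~del Barrio, A.~Gonz\'alez-Sanz, J.-M. Loubes, and D.~Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. arXiv:2505.19104, 2025.
\bibitem{dBL} E.~del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.}, 47, 2019.
\bibitem{DSS} S.~Dereich, M.~Scheutzow, and R.~Schottstedt. Constructive quantization: approximation by empirical measures. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 49, 2013.
\bibitem{FG} N.~Fournier and A.~Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields}, 162, 2015.
\bibitem{GGM} A.~Garriz-Molina, A.~Gonz\'alez-Sanz, and G.~Mordant. Infinitesimal behavior of quadratically regularized optimal transport and its relation with the porous medium equation. Preprint, 2024.
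\bibitem{GT} M.~Goldman and D.~Trevisan. Convergence of asymptotic costs for random Euclidean matching problems. \emph{Probab. Math. Phys.}, 2, 2021.
\bibitem{GNS} A.~Gonz\'alez-Sanz, M.~Nutz, and A.~J. Stromme. Finite-sample bounds for regularized optimal transport. arXiv:2606.25947, 2026.
\bibitem{HGT} M.~Huesmann, M.~Goldman, and D.~Trevisan. Asymptotics for random quadratic transportation costs. arXiv:2409.08612, 2024.
\bibitem{HS} M.~Huesmann and K.-T. Sturm. Optimal transport from Lebesgue to Poisson. \emph{Ann. Probab.}, 41, 2013.
\bibitem{HW} M.~Huesmann and A.~Wachtel. Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066, 2026.
\bibitem{HKMS} S.~Hundrieser, M.~Klatt, A.~Munk, and T.~Staudt. A unifying approach to distributional limits for empirical optimal transport. \emph{Bernoulli}, 30, 2024.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
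\bibitem{MBNW} T.~Manole, S.~Balakrishnan, J.~Niles-Weed, and L.~Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 52, 2024.
\bibitem{MNW} T.~Manole and J.~Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.}, 34, 2024.
\bibitem{Mordant} G.~Mordant. The entropic optimal (self-)transport problem: limit distributions for decreasing regularization with application to score function estimation. arXiv:2412.12007, 2024.
\bibitem{NPPT} L.~Nenna, B.~Pass, P.~Pegon, and L.~Tocquec. First-order $\Gamma$-expansion for entropic optimal transport with non-degenerate costs. arXiv:2610.10257, 2026.
\bibitem{Pal} S.~Pal. On the difference between entropic cost and the optimal transport cost. \emph{Ann. Appl. Probab.}, 34, 2024.
\bibitem{Peyre} R.~Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.}, 24, 2018.
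\bibitem{Villani} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\bibitem{Xu} Y.~Xu. Random matching between distinct distributions in two dimensions. arXiv:2610.40509, 2026.
\end{thebibliography}

\end{document}
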